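\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\T}{{\mathbb T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Nst}{N_{\rm st}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}\quad}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Uniform packing stability of toric and projective manifolds and related results}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a projective manifold of complex dimension $n$, polarized by an ample line bundle $L$, is fully packed by $N$ equal symplectic balls for every $N\ge C_nL^n$. The constant $C_n$ depends only on $n$, and the linear dependence on the degree is optimal. For all symplectic toric manifolds we determine from the moment polytope, up to a factor depending only on the dimension, the number of balls at which the packing obstructions disappear. The same holds for convex toric domains, with no regularity assumption on the boundary. The embeddings are built by an elementary method which uses neither pseudoholomorphic curves nor gauge theory. We also treat polygon spaces and symplectic blow-ups.
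\end{abstract}

\section{Introduction and main results}

A few large symplectic balls usually cannot fill a symplectic manifold, while many small ones often can. The Gromov width measures the first phenomenon. The second is called packing stability. It is known for large classes of manifolds, but in dimension at least six little is known in general about the scale at which it begins. The aim of this paper is to locate this scale for toric manifolds, and to bound it for all projective manifolds by a constant depending only on the dimension.

We first recall the definitions. Throughout, $n\ge2$. Put
$$E(a_1,\dots,a_n)=\Bigl\{z\in\C^n\Bigm|\sum_i\pi|z_i|^2/a_i<1\Bigr\},\qquad B(a)=E(a,\dots,a).$$
For a connected $2n$-dimensional symplectic manifold $(M,\omega)$ of finite volume let $\Vol(M)=\int_M\omega^n$, so that $\Vol(B(a))=a^n$. Its {\it packing numbers} are
$$p_N(M)=\sup\bigl\{Na^n/\Vol(M)\bigm| N\text{ disjoint copies of }B(a)\text{ embed symplectically in }M\bigr\}.$$
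One says that $N$ equal balls {\it fully pack} $M$ if $p_N(M)=1$. The {\it stability number} $\Nst(M)$ is the least $N_0$ such that $p_N(M)=1$ for all $N\ge N_0$. In terms of the Gromov width ${\cal W}_G$ one always has
\begin{equation}\tag{1.1}
\Nst(M)\ge \Vol(M)/{\cal W}_G(M)^n .
\end{equation}

The study of these numbers began with [Gr], [McPo] and [Tr]. Biran [Bi1], [Bi2] proved that $\Nst$ is finite for closed $4$-manifolds with rational symplectic class. Buse and Hind [BH] extended this to all dimensions, and Buse, Hind and Opshtein [BHO] removed the rationality assumption in dimension four. Also in dimension four, finiteness is known for convex toric domains [CMM] and for compact manifolds with smooth boundary [Ed], while it fails for some domains with wild boundary [CH]. Recently the qualitative Nagata--Biran--Szemberg conjecture was proved in [OA1], [OA2]. It gives, for each polarized projective manifold, a threshold beyond which the full packings can even be taken K\"ahler. The ball packings of a ball in dimension at least six were determined in [OA3].

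The thresholds in the general theorems depend on the manifold. Those of [Bi2] and [BH] grow with the integers $k$ for which $k[\omega]$ is dual to a suitable symplectic hypersurface. Such an integer is not controlled by the volume and the Gromov width. For a toric manifold it is at least the reciprocal of the length of the shortest edge of the moment polytope. We show that no dependence of this kind is needed.

Let $\T^n=\R^n/\Z^n$. For a bounded open set $\Omega\subset\R^n$ put
$$M(\Omega)=\Bigl(\Omega\times\T^n,\ \sum_i dx_i\wedge d\theta_i\Bigr).$$
For subsets of $\R^n$ we write $\Vol$ for $n!$ times Lebesgue measure, so that $\Vol(\Omega)=\Vol(M(\Omega))$. Let
$$\triangle(a_1,\dots,a_n)=\Bigl\{x\in\R^n_{>0}\Bigm|\sum_i x_i/a_i<1\Bigr\},\qquad \triangle^n(a)=\triangle(a,\dots,a).$$
The toric manifold $M_\triangle$ of a Delzant polytope $\triangle\subset\R^n$ contains $M({\rm Int}\,\triangle)$ as an open subset of full volume. Lu [Lu] estimated its Gromov width by two combinatorial invariants. The first, ${\cal W}(\triangle)$, is the supremum of those $a$ for which $\triangle$ contains a translate of $\Psi(\triangle^n(a))$ for some $\Psi\in{\rm GL}(n,\Z)$. The second was identified in [AHN] with the lattice width
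$$\Upsilon(\triangle)=\min_{u\in\Z^n\setminus\{0\}}\ \max_{x,y\in\triangle}\langle u,x-y\rangle .$$
In our normalization, which differs from that of [Lu] by a factor $2\pi$, they satisfy
\begin{equation}\tag{1.2}
{\cal W}(\triangle)\le{\cal W}_G(M_\triangle)\le\Upsilon(\triangle)\le F_n\,{\cal W}(\triangle),
\end{equation}
where $F_n$ depends only on $n$. The first inequality is in [Lu]. The second is due to [Lu] for Fano manifolds and to [BC] in general. The third is Corollary 2.2 of [AHN]. Our first result says that the same invariant governs packing stability.

\hd{Theorem 1.1.}{\it There is a constant $C_n$, depending only on $n$, such that for every Delzant polytope $\triangle\subset\R^n$, rational or not,
\begin{equation}\tag{1.3}
\frac{\Vol(\triangle)}{\Upsilon(\triangle)^n}\ \le\ \Nst(M_\triangle)\ \le\ C_n\,\frac{\Vol(\triangle)}{\Upsilon(\triangle)^n}.
\end{equation}}

Thus (1.1) is sharp for all toric manifolds up to a dimensional factor. On a general projective manifold $X$ the lattice width is replaced by the Seshadri constant
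$$\varepsilon([\omega],x)=\inf_{C\ni x}\ \frac{\int_C\omega}{{\rm mult}_xC},$$
where $C$ runs over the irreducible curves through the point $x$.

\hd{Theorem 1.2.}{\it There is a constant $C_n$, depending only on $n$, with the following property. Let $X$ be a projective manifold of complex dimension $n$, and let $\omega$ be a K\"ahler form whose class is an ample real divisor class. Then
\begin{equation}\tag{1.4}
\Nst(X,\omega)\le C_n\,\frac{\Vol(X,\omega)}{\varepsilon([\omega],x)^n}\qquad\text{for every }x\in X.
\end{equation}
If $[\omega]=c_1(L)$ for an ample line bundle $L$, then
\begin{equation}\tag{1.5}
\Nst(X,\omega)\le C_n\,L^n .
\end{equation}}

By (1.5) there is a capacity $c_n>0$ such that, in every polarized projective manifold of dimension $n$, the volume is the only obstruction to embedding any number of equal balls of capacity at most $c_n$. The bundle $L$ need not have any sections. Both theorems follow from a statement on convex sets.

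\hd{Theorem 1.3.}{\it There is a constant $\Lambda=\Lambda_n$ with the following property. Let $K\subset\R^n$ be a bounded open convex set containing a translate of $\Psi(\triangle(\Lambda a_1,\dots,\Lambda a_n))$ for some $\Psi\in{\rm GL}(n,\Z)$. Suppose that $\Vol(K)=Na_1\cdots a_n$ with $N$ an integer. Then for each $\lambda\in(0,1)$ the disjoint union of $N$ copies of $E(\lambda a_1,\dots,\lambda a_n)$ embeds symplectically in $M(K)$.}\medskip

A {\it convex toric domain} is a set $\{z\in\C^n\mid \|(\pi|z_1|^2,\dots,\pi|z_n|^2)\|<1\}$, where $\|\cdot\|$ is a norm on $\R^n$ invariant under sign changes of the coordinates.

\hd{Corollary 1.4.}{\it Every convex toric domain $X\subset\C^n$ satisfies
$$\Vol(X)/{\cal W}_G(X)^n\le\Nst(X)\le(\Lambda_n^n+1)\,\Vol(X)/{\cal W}_G(X)^n.$$}

\hd{Remark 1.5.}The constants are effective but very large, and we have not tried to optimize them. We do not compute the Gromov width itself, and we do not treat balls of different sizes. For rational and ruled $4$-manifolds much more precise information follows from [Bi1]. To our knowledge the upper bounds above are new for every $n\ge3$.\medskip

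The difficulty in Theorem 1.3 is that the boundary of $K$ may be curved, or may have arbitrarily many small faces, while the balls have a fixed size and no volume may be lost. We first cut $K$ into a bounded number of pieces, each close to a simplex in the Lipschitz sense. The remaining curvature is then removed exactly. The key observation is that two triangles of fixed size can carry a small deformation of a boundary curve from one interval to another, and that for a suitable choice of their heights this transport is {\it linear} in the deformation. What is left is a linear equation, which we solve by a geometric series.

Section 2 introduces the two operations from which all embeddings are built. The main results are proved in Section 3. Section 4 contains examples and Section 5 deals with polygon spaces. In Section 6 we discuss blow-ups and Seshadri constants.

\section{Preliminaries on cutting and shaking}

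\noindent{\bf 2.1. Two moves.}\quad A {\it region} is a bounded open subset of $\R^n$. We consider two moves on finite lists of regions.
\begin{description}
\item[Cutting.] Replace a region by finitely many pairwise disjoint regions contained in it.
\item[Shaking.] Suppose that $\Omega$ meets each line parallel to the $i$-th axis in an interval, possibly empty. Let $\ell$ be the length of this interval, as a function of the other coordinates. Replace $\Omega$ by $S_i\Omega=\{0<x_i<\ell\}$.
\end{description}
The set $S_i\Omega$ is open because $\ell$ is lower semicontinuous. Shaking preserves volume, inclusions and convexity. We write $\Omega\Rightarrow\Omega_1\sqcup\dots\sqcup\Omega_m$ if the list on the right arises from $\Omega$ by finitely many moves.

Shaking is a classical operation of convex geometry, going back to Blaschke. The next lemma is a version with parameters of a construction of Traynor [Tr]; see also [Sch]. For polytopes a similar operation arises from toric degenerations [PT].

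\hd{Lemma 2.1.}{\it If $\Omega\Rightarrow\Omega_1\sqcup\dots\sqcup\Omega_m$, then every compact subset of the disjoint union of the $M(\Omega_j)$ has a neighborhood which embeds symplectically in $M(\Omega)$.}

\hd{Proof.}The conclusion is transitive, and it is obvious for a cut. So let $A\subset S_1\Omega$ be compact, and write $x'=(x_2,\dots,x_n)$. On the projection of $\Omega$ there are smooth functions $\alpha(x')$ and $\lambda(x')>0$ such that $[\alpha,\alpha+\lambda]\times\{x'\}\subset\Omega$ and $A\subset\{x_1<\lambda(x')\}$. Indeed, constant functions work locally, and the conditions are convex in $(\alpha,\lambda)$, so a partition of unity applies. Choose $\eta>0$ with $A\subset\{x_1<(1-\eta)\lambda(x')\}$.

Let $(\varphi_1,\varphi_2)$ be a symplectic embedding of the open disc of area $1-\eta$ in $(0,1)^2$. Use the coordinates $r=\pi|z|^2$ and $\theta_1\in\R/\Z$ on the disc. Then $\varphi_1d\varphi_2-r\,d\theta_1=dh$ for some function $h$. Substitute $r=x_1/\lambda(x')$ and set
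$$X_1=\alpha+\lambda\varphi_1,\quad \Theta_1=\varphi_2,\qquad X_j=x_j,\quad \Theta_j=\theta_j-\varphi_2\,\partial_j\alpha-h\,\partial_j\lambda\quad(j\ge2).$$
We have
$$X_1d\Theta_1-x_1d\theta_1=d(\alpha\varphi_2+\lambda h)-\varphi_2\,d\alpha-h\,d\lambda .$$
Differentiating gives $\sum dX_j\wedge d\Theta_j=\sum dx_j\wedge d\theta_j$. The map takes values in $M(\Omega)$. It is injective, since the image of a point determines successively $x'$, $(x_1,\theta_1)$ and the other $\theta_j$.\qed

We shall also use the following well-known fact.

\hd{Lemma 2.2.}([Tr], [Sch, Lemma 5.3.1]) {\it For $0<\lambda<1$ the ellipsoid $E(\lambda a_1,\dots,\lambda a_n)$ embeds symplectically in $M(\triangle(a_1,\dots,a_n))$, with relatively compact image.}

\hd{2.2. Rescaling and splitting.}The relation $\Rightarrow$ has more symmetry than the symplectic embedding problem. We record three consequences of its definition.

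\begin{description}
\item[(R1)] The moves commute with every positive diagonal matrix.
\item[(R2)] Write points as $(x,p)\in\R^k\times U$, with $U\subset\R^{n-k}$ open. Cuts and the shakings $S_1,\dots,S_k$ act separately on the slices $p={\rm const}$. They commute with $(x,p)\mapsto(D(p)x,p)$ for every continuous family $D(p)$ of positive diagonal matrices.
\item[(R3)] For a bounded continuous function $g\ge0$ on a region of $\R^{n-1}$ put $R(g)=\{(x,y)\mid 0<y<g(x)\}$. Then
$$R(g_1+\dots+g_m)\Rightarrow R(g_1)\sqcup\dots\sqcup R(g_m).$$
\end{description}
For (R3) one cuts along the graphs of the partial sums and shakes in the direction of $y$. Applying it in each direction in turn, we see that for positive integers $k_i$
\begin{equation}\tag{2.1}
\triangle(k_1a_1,\dots,k_na_n)\ \Rightarrow\ k_1\cdots k_n\text{ copies of }\triangle(a_1,\dots,a_n).
\end{equation}

Finally, we write $\Omega\leadsto\Omega'$ if
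$$\Omega\Rightarrow D_1\Omega'\sqcup\dots\sqcup D_m\Omega',\qquad \sum_j\det D_j=1,$$
where the $D_j$ are positive {\it rational} diagonal matrices. Whenever we use this sign, {\it the list $D_1,\dots,D_m$ depends only on $n$ and on the step of the argument}, and not on $\Omega$. The relation is transitive and is compatible with (R1). It is compatible with (R2) if only $S_1,\dots,S_k$ are used and the $D_j$ fix the coordinates $p$.

\section{Proof of the main theorems}

The constants implied by $O(\cdot)$ depend only on $n$. A bound on the {\it slope} of a function means the same bound on all its difference quotients.

\hd{3.1. Transport of a deformation.}For a closed interval $I$ let $\Lip_0(I)$ be the space of Lipschitz functions on $\R$ which vanish outside $I$. If $J$ is another interval and $T:I\to J$ is the increasing affine bijection, define $T_{IJ}:\Lip_0(I)\to\Lip_0(J)$ by
$$(T_{IJ}u)(Tx)=\frac{|I|}{|J|}\,u(x).$$
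This operator preserves integrals, and $T_{JJ'}T_{IJ}=T_{IJ'}$.

\hd{Lemma 3.1.}{\it Let $a<b<c<d$, $I=[a,b]$ and $J=[c,d]$. Let $h,h'>0$ satisfy
\begin{equation}\tag{3.1}
h'(c-a)(d-c)=h(d-b)(b-a).
\end{equation}
Let $F$ be the piecewise linear function with nodes $(a,0)$, $(b,h)$, $(c,h')$, $(d,0)$, extended by zero. If $u\in\Lip_0(I)$ has a sufficiently small Lipschitz constant, then
$$R(F+u-T_{IJ}u)\ \Rightarrow\ \triangle(c-a,h)\sqcup\triangle(d-b,h').$$}

\hd{Proof.}For $x\in I$ put $\sigma=(x-a)/(b-a)$ and $e=u(x)/h$, and define
$$t=\sigma+e,\qquad t'=1-\sigma-\frac{c-a}{d-b}\,e,$$
$$x'=x+(c-a)(1-t),\qquad x''=x'+(d-b)(1-t').$$
Substitution gives
\begin{equation}\tag{3.2}
x'=c-(c-b)\sigma-(c-a)e,\qquad x''=c+(d-c)\sigma=Tx.
\end{equation}
If $\Lip(u)$ is small, all these functions of $x$ are strictly monotone. As $x$ runs from $a$ to $b$, $t$ runs from $0$ to $1$, $t'$ from $1$ to $0$, $x'$ from $c$ to $b$, and $x''$ from $c$ to $d$. Hence the formulas
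$$g_1(x)=g_1(x')=ht,\qquad g_2(x')=g_2(x'')=h't'$$
define continuous functions supported in $[a,c]$ and $[b,d]$ respectively. The set $\{g_1>ht\}$ is the interval $(x,x')$, of length $(c-a)(1-t)$. The set $\{g_2>h't'\}$ is the interval $(x',x'')$, of length $(d-b)(1-t')$. Therefore
$$S_1R(g_1)=\triangle(c-a,h),\qquad S_1R(g_2)=\triangle(d-b,h').$$

By (R3) it remains to check that $g_1+g_2=F+u-T_{IJ}u$. On $I$ we have $ht=F(x)+u(x)$. On $J$, (3.1) and (3.2) give
$$h't'=h'(1-\sigma)-\frac{b-a}{d-c}\,u(x)=F(Tx)-(T_{IJ}u)(Tx).$$
On $[b,c]$ we must compare
$$F(x')=h'+(h-h')\Bigl(\sigma+\frac{c-a}{c-b}\,e\Bigr)\quad\text{and}\quad ht+h't'=h'+(h-h')\sigma+\Bigl(h-h'\frac{c-a}{d-b}\Bigr)e.$$
The equality of the two coefficients of $e$ is equivalent to (3.1).\qed

The point of (3.1) is that $x''$ does not depend on $u$. We next solve the resulting linear equation. Let ${\cal L}=\{f\in\Lip_0([0,1])\mid\int f=0\}$.

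\hd{Lemma 3.2.}{\it There are finitely many pairs $I_j,J_j\subset[0,1]$ of disjoint closed intervals with rational endpoints, $I_j$ lying to the left of $J_j$, and linear maps ${\cal L}\ni f\mapsto u_j\in\Lip_0(I_j)$, such that
$$f=\sum_j\,(u_j-T_{I_jJ_j}u_j),\qquad \Lip(u_j)=O(\Lip(f)).$$
On sets where $\Lip(f)$ is bounded these maps are continuous in the uniform norm.}

\hd{Proof.}The order of the two intervals is immaterial, because $u-T_{IJ}u=v-T_{JI}v$ for $v=-T_{IJ}u$. Any two intervals of length at most $1/3$ in $[0,1]$ are disjoint from a common third one, through which $T_{IJ}$ factors. We may therefore use the terms $u-T_{IJ}u$ for arbitrary rational intervals $I,J\subset[0,1]$ of length at most $1/3$.

Put $J=[1/3,2/3]$, $m=144$, $\chi(t)=\max(1-|t|,0)$ and $\chi_k(x)=\chi(mx-k)$. For $0\le k\le m$ let $I^k=[\frac{k-1}m,\frac{k+1}m]\cap[0,1]$. The $\chi_k$ sum to $1$ on $[0,1]$, and $\chi_kf\in\Lip_0(I^k)$. Define $A:{\cal L}\to{\cal L}$ by
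$$Af=\sum_kT_{I^kJ}(\chi_kf).$$
This operator is bounded for the Lipschitz norm and for the uniform norm, and $Af$ vanishes outside $J$.

Suppose that $f\in{\cal L}$ itself vanishes outside $J$. Then for $|t|\le1$
$$(Af)\Bigl(\frac12+\frac t6\Bigr)=6\chi(t)\Sigma(t),\qquad \Sigma(t)=\frac1m\sum_kf\Bigl(\frac{k+t}m\Bigr).$$
Since $\Sigma(t)$ is a Riemann sum for $\int f=0$, we have $|\Sigma|\le\Lip(f)/m$. Fewer than $m$ terms contribute, so also $\Lip(\Sigma)\le\Lip(f)/m$. Hence
$$\Lip(Af)\le\frac{72}{m}\Lip(f)=\frac12\Lip(f).$$

For arbitrary $f\in{\cal L}$ the series $w=\sum_{\nu\ge0}A^\nu f$ therefore converges in ${\cal L}$, and
$$f=w-Aw=\sum_k\bigl(\chi_kw-T_{I^kJ}(\chi_kw)\bigr).$$
The series converges uniformly on sets where $\Lip(f)$ is bounded, which gives the continuity.\qed

The use of a rescaling to gain a contraction is modelled on Mather's proof [Ma] that groups of diffeomorphisms are perfect. Perfectness also plays a central role in Edtmair's work [Ed] on packing stability in dimension four.

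\hd{3.2. Curved triangles.}Let $U\subset\R^{n-2}$ be a region, or a point if $n=2$. For $p\in U$ let $g_p:[0,L_p]\to\R$ satisfy
\begin{equation}\tag{3.3}
g_p(L_p)=0,\qquad \text{the slope of }g_p\text{ lies in }[-1-\delta,-1+\delta],\qquad \int_0^{L_p}g_p=\frac12 .
\end{equation}
Assume that $g_p$, extended by zero, depends continuously on $p$ in the uniform norm.

\hd{Proposition 3.3.}{\it If $\delta$ is smaller than an absolute constant, then
$$\{(x,y,p)\mid p\in U,\ (x,y)\in R(g_p)\}\ \leadsto\ \triangle^2(1)\times U.$$
The shakings and the diagonal matrices involve only the coordinates $x$ and $y$.}

\hd{Proof.}We describe the moves for one function $g$. All the curves along which we cut depend continuously on $g$. So the pieces sweep out open sets as $p$ varies, and the same moves apply to the whole family. Note that (3.3) implies $L=1+O(\delta)$ and $g(x)=1-x+O(\delta)$.

\smallskip\noindent{\it Step 1: the case $L=g(0)=1$.} Here $g=1-x+f$ with $f\in{\cal L}$ and $\Lip(f)\le\delta$. For each pair $I_j,J_j$ of Lemma 3.2 fix a function $F_j$ as in Lemma 3.1. Take its heights rational, and so small that $F_0=1-x-\sum_jF_j\ge0$ on $[0,1]$. These choices do not depend on $g$. Then
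$$g=F_0+\sum_j\,(F_j+u_j-T_{I_jJ_j}u_j).$$
For small $\delta$, (R3) and Lemma 3.1 turn $R(g)$ into $R(F_0)$ and a fixed list of triangles $\triangle(a,b)$ with $a,b\in\Q$. Cut $R(F_0)$ into triangles with rational vertices. Applying $S_2$ and then $S_1$ turns each of them into some $\triangle(a,b)$ with $a,b\in\Q$. No area has been lost, so $R(g)\leadsto\triangle^2(1)$.

\smallskip\noindent{\it Step 2: the case $g(\tau)=1-\tau$, where $\tau=1/2$ or $\tau=1/3$.} Put $A=1/\tau$ and $B=1/(1-\tau)$. Apply $\diag(A,B)$, and call the new function $g$ again. Its graph passes through $P=(1,1)$, its slope is $1-B+O(\delta)$, and the area under it is $AB/2=(A+B)/2$. Consider the curves
$$y=\beta(x):=g(x)-(B-\tfrac23)(1-x),\qquad x=\alpha(y):=g^{-1}(y)-(A-\tfrac13)(1-y),$$
for $x,y\in[0,1]$. The first joins a point $(0,b)$ to $P$, where $b=\frac23+O(\delta)$, and $\beta$ has slope $\frac13+O(\delta)$. The second joins a point $(a,0)$ to $P$, where $a=\frac13+O(\delta)$, and $\alpha$ has slope $\frac23+O(\delta)$.

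Let $\gamma$ be the piecewise linear function with nodes $(0,0)$, $(a,\frac13)$, $(\frac23,b)$, $(1,1)$, plus a multiple of a fixed Lipschitz bump supported in $[\frac34,\frac78]$. Choose the multiple so that the region $\Omega_1$ bounded by $\gamma$, $\alpha$ and the $x$-axis has area $\frac16$. The multiple is $O(\delta)$, so $\gamma$ has slope $1+O(\delta)$.

The three curves meet only at $P$, and they cut $R(g)$ into four pieces. The piece above $\beta$ is taken by $S_2$ to $\triangle(1,B-\frac23)$. The piece to the right of $\alpha$ is taken by $S_1$ to $\triangle(A-\frac13,1)$. The other two are $\Omega_1$ and a region $\Omega_2$, whose area must be $\frac13$.

The length of the vertical chords of $\Omega_1$ increases on $[0,a]$ from $0$ to exactly $\frac13$, with slope $1+O(\delta)$. It decreases to $0$ on $[a,1]$, with slope $-\frac12+O(\delta)$. So $S_1S_2\Omega_1$ is the region under a graph from $(0,\frac13)$ to $(1,0)$ of slope $-\frac13+O(\delta)$. In the same way $S_2S_1\Omega_2$ is the region under a graph from $(0,1)$ to $(\frac23,0)$ of slope $-\frac32+O(\delta)$. After applying $\diag(1,3)$ and $\diag(\frac32,1)$ respectively, both have area $\frac12$ and fall under Step 1.

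\smallskip\noindent{\it Step 3: the general case.} A linear combination $\psi$ of three fixed Lipschitz bumps with disjoint supports in $(\frac14,\frac34)$ can be chosen so that
$$(g+\psi)(\tfrac12)=\tfrac12,\qquad (g-\psi)(\tfrac13)=\tfrac23,\qquad \int\psi=0 .$$
Its coefficients are $O(\delta)$. By (R3), $R(g)\Rightarrow R(\frac{g+\psi}2)\sqcup R(\frac{g-\psi}2)$, and Step 2 applies to $g+\psi$ and to $g-\psi$.\qed

\hd{3.3. Curved simplices.}A {\it $\delta$-corner} in $\R^n$ is a nonempty set $\Omega=\{x\in\R^n_{>0}\mid\rho(x)<0\}$, where $\rho:\R^n_{\ge0}\to\R$ satisfies
\begin{equation}\tag{3.4}
(1-\delta)t\le\rho(x+te_i)-\rho(x)\le(1+\delta)t\qquad(t\ge0,\ 1\le i\le n).
\end{equation}
With $d=-\rho(0)$ we then have
\begin{equation}\tag{3.5}
\triangle^n\bigl(d/(1+\delta)\bigr)\subset\Omega\subset\triangle^n\bigl(d/(1-\delta)\bigr).
\end{equation}

\hd{Proposition 3.4.}{\it There are $\delta_n>0$ and a positive integer $q=q_n$ such that every $\delta_n$-corner $\Omega\subset\R^n$ with $\Vol(\Omega)=1$ satisfies
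$$\Omega\ \Rightarrow\ q^n\text{ copies of }\triangle^n(1/q).$$}

\hd{Proof.}It suffices to prove $\Omega\leadsto\triangle^n(1)$. We can then take for $q$ a common denominator of the entries of the matrices $D_j$ and use (2.1).

Say that a corner has {\it type $k$} if $\rho$ depends on $x_1,\dots,x_k$ only through $s=x_1+\dots+x_k$. Every corner has type $1$, and a corner of type $n$ and volume $1$ is $\triangle^n(1)$. We show, for $k<n$ and small $\delta$, that a $\delta$-corner $\Omega$ of type $k$ satisfies $\Omega\leadsto\Omega'$ for an $O(\delta)$-corner $\Omega'$ of type $k+1$ with the same volume. The proposition then follows in $n-1$ steps.

Write $y=x_{k+1}$, $p=(x_{k+2},\dots,x_n)$ and $d(p)=-\rho(0,p)$. If $d(p)>0$, the slice $\Omega_p$ is a $\delta$-corner in $\R^{k+1}$. Let $r(p)^{k+1}$ be $(k+1)!$ times its Lebesgue measure, and let $l(p)$ be the supremum of $s$ on it. By (3.5) both $r(p)$ and $l(p)$ are $(1+O(\delta))d(p)$. If $d(p)\le0$, put $r(p)=d(p)$. Then $r$ is continuous, and we define
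$$\Omega'=\{x\in\R^n_{>0}\mid s+y-r(p)<0\}.$$
It has the same volume as $\Omega$.

\smallskip\noindent{\it Step 1: $\Omega'$ is an $O(\delta)$-corner.} Suppose $d(p)>0$, and let $p'$ arise from $p$ by increasing one coordinate by $t$. The set $\Omega_p\setminus\Omega_{p'}$ lies between the two shells $\{-(1\mp\delta)t\le\rho(\cdot,p)<0\}$. Measuring these along lines parallel to the $y$-axis and using (3.4), we get
$$r(p)^{k+1}-r(p')^{k+1}=(1+O(\delta))\,(k+1)\,l(p)^k\,t+o(t)\qquad(t\downarrow0).$$
So the right Dini derivatives of $r$ in each coordinate are $-1+O(\delta)$. Where $d(p)\le0$ this follows directly from (3.4). Hence $s+y-r(p)$ satisfies (3.4) with $O(\delta)$ in place of $\delta$.

\smallskip\noindent{\it Step 2: straightening the slices.} Put $h=r^{k+1}/l^k$. Using (R2), divide $x_1,\dots,x_k$ by $l(p)$ and $y$ by $h(p)$. The slice becomes the region under the graph of $1-s+f(s)$ over $\triangle^k(1)$. Here $f=f_p$ depends continuously on $p$, and
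$$f(1)=0,\qquad \Lip(f)=O(\delta),\qquad \int_0^1s^{k-1}f(s)\,ds=0 .$$
Let $\varphi(s)=\int_0^1t^{k-1}f(ts)\,dt$ and $e=f-k\varphi$. Both have Lipschitz constant $O(\delta)$. Moreover $s\varphi'=e$ and $\varphi(1)=e(1)=e(0)=0$. For $1\le i\le k$ put
$$f_i(x)=k\,\frac{\partial}{\partial x_i}\bigl(x_i\varphi(s)\bigr)=k\varphi(s)+k\,\frac{x_i}{s}\,e(s).$$
The average of $f_1,\dots,f_k$ is $f(s)$.

Fix $i$ and fix the coordinates $x_j$ with $j\le k$, $j\ne i$. Let $\hat s$ be their sum, and regard $f_i$ as a function of $x_i\in[0,1-\hat s]$. It vanishes at the right endpoint, and its integral is $k(1-\hat s)\varphi(1)=0$. Its Lipschitz constant is $O(\delta)$, because $e(s)=O(\delta s)$ and $0\le\partial(x_i/s)/\partial x_i\le1/s$. In particular $1-s+f_i>0$ on $\triangle^k(1)$, and (R3) splits the region into the $k$ regions $R((1-s+f_i)/k)$.

After division of $x_i$ and $y$ by $1-\hat s$, the $(x_i,y)$-slices of $R(1-s+f_i)$ satisfy (3.3) with $O(\delta)$ in place of $\delta$. Apply Proposition 3.3, with all other coordinates as parameters, and undo the rescalings. We obtain
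$$\Omega\leadsto\{x\in\R^n_{>0}\mid d(p)>0,\ s/l(p)+y/h(p)<1\}.$$

\smallskip\noindent{\it Step 3: equalizing the intercepts.} The $p$-slices are now $\triangle(l,\dots,l,h)$. Put $h_i=h(l/r)^i$, so that $h_0=h$ and $h_k=r$. For $i=1,\dots,k$ in turn, we replace the intercepts $(l,h_{i-1})$ on the $x_i$- and $y$-axes by $(r,h_i)$. The $(x_i,y)$-slices before and after this replacement are $\triangle(tl,th_{i-1})$ and $\triangle(tr,th_i)$, where $t>0$ is a continuous function of the other coordinates. They have the same area, and $l/r=1+O(\delta)$. So Proposition 3.3 and (R2) realize the replacement by $\leadsto$. The last region is $\Omega'$.\qed

\hd{3.4. Proof of Theorem 1.3.}Translations and elements of ${\rm GL}(n,\Z)$ lift to symplectomorphisms, so we may assume $K\supset\triangle(\Lambda a_1,\dots,\Lambda a_n)$. By (R1) and Lemmas 2.1 and 2.2 it suffices to prove the following for $\Lambda$ large:
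\begin{equation}\tag{3.6}
\text{if }K\supset\triangle^n(\Lambda)\text{ and }\Vol(K)=N\in\Z,\text{ then }K\Rightarrow N\text{ copies of }\triangle^n(1).
\end{equation}
Let $q$ be as in Proposition 3.4, and put $m=4^nq$ and $Q=m^{n-1}q$. We first choose $\delta$ small compared with $\delta_n$, and then $\Lambda$ large. Both depend only on $n$.

\smallskip\noindent{\it Step 1: normalization.} Call a subset of $\R^n_{>0}$ {\it down-closed} if it is preserved when a coordinate is decreased to a positive value. If a set has this property for the coordinate $x_i$, then the length of its chords in any other coordinate direction is nonincreasing in $x_i$. So the property survives further shakings. Applying $S_1,\dots,S_n$ thus makes $K$ convex and down-closed, and it still contains $\triangle^n(\Lambda)$.

Let $j\in\{0,\dots,Q-1\}$ be the residue of $N$ modulo $Q$. If $j>0$, cut off $\triangle(1,\dots,1,j)$, which gives $j$ copies of $\triangle^n(1)$ by (2.1). The rest is convex and contains $e_1+\triangle^n(\Lambda-1)$. Shake it again in all directions. So we may assume that $K$ is convex and down-closed, that it contains $\triangle^n(\Lambda-1)$, and that $\Vol(K)\in Q\Z$.

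Let $\alpha_i=\sup_Kx_i\ge\Lambda-1$ and $K_0=\diag(\alpha)^{-1}K$. Reflecting $K_0$ in the coordinate hyperplanes, we see that $K_0=\{x\in\R^n_{>0}\mid\|x\|<1\}$ for a norm $\|\cdot\|$. This norm is nondecreasing in each $|x_i|$, and $|x|_\infty\le\|x\|\le|x|_1$. The volume of $K_0$ is a multiple of $\nu=Q/(\alpha_1\cdots\alpha_n)\le Q/(\Lambda-1)^n$.

\smallskip\noindent{\it Step 2: cutting into narrow cones.} For vectors $w_1,\dots,w_n\in\R^n_{\ge0}$ of determinant $1$ put
$$\Omega(w)=\Bigl\{t\in\R^n_{>0}\Bigm|\ \Bigl\|\sum_it_iw_i\Bigr\|<1\Bigr\}.$$
This set is down-closed. Its volume is that of the part of $K_0$ in the cone spanned by the $w_i$. For the standard basis it equals $K_0$.

Given $i\ne j$ and a real number $\lambda>0$, cut $\Omega(w)$ along $t_j=\lambda t_i$. Apply $S_j$ to the part $t_j>\lambda t_i$ and $S_i$ to the other part. Since $\Omega(w)$ is down-closed, these shakings are linear shears, and
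\begin{equation}\tag{3.7}
\Omega(w)\Rightarrow\Omega(w')\sqcup\Omega(w'').
\end{equation}
Here $w'$ arises from $w$ by replacing $w_i$ with $w_i+\lambda w_j$, and $w''$ by replacing $w_j$ with $w_j+\lambda^{-1}w_i$. Let $\sigma(w)$ be the simplex with vertices $v_i=w_i/|w_i|_1$. Then (3.7) divides $\sigma(w)$ in two at an arbitrarily prescribed point of an arbitrarily prescribed edge.

We only use points in the middle third of an edge. Suppose that a simplex has Euclidean diameter at most $D$, and call an edge {\it long} if its squared length exceeds $\frac9{11}D^2$. If $v=(1-\mu)v_i+\mu v_j$ lies in the middle third of a long edge, then for every $k$
$$|v-v_k|^2=(1-\mu)|v_i-v_k|^2+\mu|v_j-v_k|^2-\mu(1-\mu)|v_i-v_j|^2\le\tfrac9{11}D^2 .$$
So both halves have fewer long edges, and none remain after $\binom n2$ generations. Repeating this, after at most $H=H(n,\delta)$ generations all simplices have $\ell_1$-diameter at most $\delta/(4n)$.

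Since $K_0\supset\triangle^n(1)$, every set $\Omega(w)$ which occurs has volume at least $3^{-H}$. For the same reason, the volume of $\Omega(w')$ varies by at least $3^{-H}$ as the dividing point moves across the middle third. For large $\Lambda$ we have $\nu\le3^{-H}$. We can therefore choose each dividing point so that all volumes remain multiples of $\nu$.

Consider one of the final sets $\Omega(w)$. It lies in the box with sides $1/\|w_i\|$. These sides are at most $1$, because the vectors $w_i$ have only increased. Hence each side is at least $3^{-H}/n!$. Put $u_i=w_i/\|w_i\|$ and
$$\widehat\Omega=\Bigl\{t\in\R^n_{>0}\Bigm|\ \Bigl\|\sum_it_iu_i\Bigr\|<1\Bigr\}\supset\triangle^n(1).$$
As $\|v_i\|\ge1/n$, we have $\|u_i-u_j\|\le2n|v_i-v_j|_1\le\delta/2$.

Let $z$ be a convex combination of the $u_j$, and let $\xi$ be a functional of norm $1$ with $\xi(z)=\|z\|$. Then $\|z-u_i\|\le\delta/2$, so $\xi(u_i)\ge\|z\|-\delta/2\ge1-\delta$. It follows that
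$$(1-\delta)t\le\|cz+tu_i\|-\|cz\|\le t\qquad(c,t\ge0).$$
Thus $\widehat\Omega$ is a $\delta$-corner, and $1\le\Vol(\widehat\Omega)\le(1-\delta)^{-n}$.

Now apply $\diag(\alpha)$ again. We have turned $K$, without loss of volume, into regions $\diag(\beta)\widehat\Omega$ with
\begin{equation}\tag{3.8}
\beta_i\ge(\Lambda-1)3^{-H}/n!,\qquad \Vol\bigl(\diag(\beta)\widehat\Omega\bigr)\in Q\Z .
\end{equation}

\smallskip\noindent{\it Step 3: making the intercepts integral.} We need an arithmetic fact. {\it Let $b_1,\dots,b_k\le B$ be positive integers. Then every integer $Y\ge G_k:=4^kBb_1\cdots b_k$ is a nonnegative integral combination of the products $\prod_i(b_i+\epsilon_i)$, $\epsilon\in\{0,1\}^k$.} This is clear for $k=0$. For $k\ge1$ we have $Y-(2b_k+1)G_{k-1}\ge b_k^2$, and every integer at least $b_k^2$ is a nonnegative integral combination of $b_k$ and $b_k+1$. So $Y=b_kY'+(b_k+1)Y''$ with $Y',Y''\ge G_{k-1}$, and induction applies.

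Take a region as in (3.8), of volume $QY$. Renumber the coordinates so that $\beta_n$ is the largest $\beta_i$. Put $b_i=\lfloor\beta_i/m\rfloor$ for $i<n$, and $B=\max b_i$. Then
$$Y\ge\frac{\beta_1\cdots\beta_n}{m^{n-1}q}\ge4^nB\,b_1\cdots b_{n-1}.$$
Hence $Y=\sum_\epsilon c_\epsilon\prod_{i<n}(b_i+\epsilon_i)$ with integers $c_\epsilon\ge0$. By (R3), split the region in the direction of $x_n$ in these proportions. For $c_\epsilon>0$ the corresponding part has the form $\diag(\beta_1,\dots,\beta_{n-1},\beta')\widehat\Omega$. Its volume is $A_1\cdots A_n$, where
$$A_i=m(b_i+\epsilon_i)\quad(i<n),\qquad A_n=qc_\epsilon .$$

The image of this part under $\diag(A)^{-1}$ is $\diag(\kappa)\widehat\Omega$ for some $\kappa$, and has volume $1$. For large $\Lambda$, (3.8) gives $|\kappa_i-1|\le\delta$ for $i<n$. Comparing volumes, we get $\kappa_n=1+O(\delta)$. So this image is an $O(\delta)$-corner, and Proposition 3.4 applies to it. By (R1) the part turns into $q^n$ copies of $\triangle(A_1/q,\dots,A_n/q)$. The numbers $A_i/q$ are integers, so (2.1) yields $A_1\cdots A_n$ copies of $\triangle^n(1)$. No volume has been lost at any stage, and (3.6) follows.\qed

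\hd{3.5. Proof of Theorem 1.1 and Corollary 1.4.}The lower bounds follow from (1.1) and (1.2). Put $V=\Vol(\triangle)$ and $W={\cal W}(\triangle)$. If $N>\Lambda^nV/W^n$, then $a=(V/N)^{1/n}$ satisfies $\Lambda a<W$. Theorem 1.3 gives $p_N(M_\triangle)=1$. Since $V\ge W^n$, we obtain
$$\Nst(M_\triangle)\le(\Lambda^n+1)\,V/W^n\le(\Lambda^n+1)F_n^n\,V/\Upsilon(\triangle)^n.$$

A convex toric domain $X$ contains $M(K)$ as a subset of full volume, where $K=\{x\in\R^n_{>0}\mid\|x\|<1\}$. Put $W=\min_i1/\|e_i\|$. Then $K\supset\triangle^n(W)$, and $X$ lies between a ball and a cylinder of capacity $W$. So ${\cal W}_G(X)=W$ by the nonsqueezing theorem [Gr], and the same argument applies.\qed

\hd{3.6. Proof of Theorem 1.2.}We approximate $X$ by a set $M(K)$, using the degeneration behind Newton--Okounkov bodies. This idea is due to Kaveh [Ka] and Witt Nystr\"om [WN]. We include the short argument, following the approach of the latter.

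Put $V=\Vol(X,\omega)$ and $\varepsilon=\varepsilon([\omega],x)$, and recall that $\varepsilon^n\le V$. Let $N\ge(2\Lambda)^nV/\varepsilon^n$. We show that $p_N(X,\omega)=1$.

Fix a small $\eta>0$. Choose a rational class $\xi$ such that $[\omega]-\xi$ and $\xi-(1-\eta)[\omega]$ are ample. For large divisible $k$ let $L_k$ be a very ample line bundle of class $k\xi$, taken among the powers of one ample bundle. Since $\varepsilon(\xi,x)\ge(1-\eta)\varepsilon$, Demailly's description of the Seshadri constant [La, Theorem 5.1.17] shows that $L_k$ generates $s$-jets at $x$ for some $s\ge k\varepsilon/2$. By asymptotic Riemann--Roch, $n!\,h^0(L_k)\ge(1-\eta)^{n+1}k^nV$ for large $k$.

Choose holomorphic coordinates $z$ centered at $x$ and a local trivialization of $L_k$. Choose rationally independent numbers $\gamma_1,\dots,\gamma_n\in(1,1+1/s)$. The {\it leading exponent} of a nonzero section $\sum c_\alpha z^\alpha$ is the $\alpha$ with $c_\alpha\ne0$ which minimizes $\langle\gamma,\alpha\rangle$. By Gaussian elimination the set ${\cal A}$ of leading exponents has $h^0(L_k)$ elements. By the choice of $\gamma$ it contains all $\alpha\in\Z^n_{\ge0}$ with $|\alpha|_1\le s$.

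The convex hull $P$ of ${\cal A}$ therefore contains $\triangle^n(s)$, and the unit cubes $\alpha+[0,1]^n$, $\alpha\in{\cal A}$, lie in $(1+n/s)P$. So we can fix $k$ with $\Vol(P/k)\ge(1-\eta)^{n+2}V$. Choose an open convex set $K$ with
$$\triangle^n(\varepsilon/2)\subset K\subset P/k,\qquad \Vol(K)=(1-\eta)^{n+2}V .$$
By Theorem 1.3, $N$ equal balls fully pack $M(K)$.

For $\alpha\in{\cal A}$ choose a section $s_\alpha$ with leading term $z^\alpha$. These sections form a basis of $H^0(X,L_k)$. Let $\omega'$ be a K\"ahler form in the class $[\omega]-\xi$. For $\tau>0$ put
$$\omega_\tau=\omega'+\frac{i}{2\pi k}\,\partial\bar\partial\log\sum_{\alpha\in{\cal A}}\bigl|\tau^{-\langle\gamma,\alpha\rangle}s_\alpha\bigr|^2 .$$
This is a K\"ahler form on $X$ in the class $[\omega]$. By Moser's theorem $(X,\omega_\tau)$ is symplectomorphic to $(X,\omega)$.

Pull $\omega_\tau$ back by $z\mapsto(\tau^{\gamma_1}z_1,\dots,\tau^{\gamma_n}z_n)$. For small $\tau$ this map embeds any given bounded subset of $\C^n$ in the coordinate chart. As $\tau\to0$, the pullback of $\tau^{-\langle\gamma,\alpha\rangle}s_\alpha$ tends to $z^\alpha$ locally uniformly, and that of $\omega'$ tends to $0$. So the pullbacks of $\omega_\tau$ converge smoothly on compact sets to
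$$\omega_0=\frac{i}{2\pi k}\,\partial\bar\partial\log\sum_{\alpha\in{\cal A}}|z^\alpha|^2 .$$
The moment map identifies $((\C^*)^n,\omega_0)$ with $M({\rm Int}(P/k))$, which contains $M(K)$.

Take $N$ disjoint closed symplectic balls of capacity $a$ in $M(K)$, and let $a'<a$. On each ball the difference between $\omega_0$ and the pullback of $\omega_\tau$ has a primitive which tends smoothly to $0$. For small $\tau$, Moser's method therefore gives inside each ball a ball of capacity $a'$ for $\omega_\tau$. Hence $p_N(X,\omega)\ge(1-\eta)^{n+2}$. Letting $\eta\to0$ gives $p_N(X,\omega)=1$. This proves (1.4) with the constant $(2\Lambda)^n+1$.

Finally, if $[\omega]=c_1(L)$ with $L$ ample, then $\varepsilon([\omega],x)\ge1/n$ at a very general point $x$, by the theorem of Ein, K\"uchle and Lazarsfeld [EKL]. So (1.4) and (1.5) both hold with $C_n=n^n((2\Lambda)^n+1)$.\qed

\section{Examples}

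\noindent{\bf Example 4.1.}\quad Let $X=\C P^{n-1}\times\C P^1$ and $L={\cal O}(k,1)$. The moment polytope has lattice width $1$, and $L^n=nk^{n-1}$. By Theorem 1.1,
$$L^n\le\Nst(X,c_1(L))\le C_nL^n .$$
So the linear growth in (1.5) cannot be improved.

\hd{Example 4.2.}Let $\triangle_j$ be Delzant polytopes converging to a Euclidean ball in the Hausdorff metric. The lengths of their edges tend to zero, and the second Betti numbers of $M_{\triangle_j}$ tend to infinity. If the polytopes are rational, the least integer which makes the symplectic class integral also tends to infinity. Nevertheless, by Theorem 1.1 there is one number $N_0$ such that all these manifolds are fully packed by $N$ equal balls for every $N\ge N_0$. Theorem 1.3 gives the same for the limit, which is a disc cotangent bundle of the flat torus $\T^n$.

\hd{Example 4.3.}The polydisc with factors of areas $a_1\le\dots\le a_n$ is a convex toric domain of Gromov width $a_1$. By Corollary 1.4 its stability number is comparable to $a_2\cdots a_n/a_1^{n-1}$, with constants depending only on $n$. The same holds for $E(a_1,\dots,a_n)$. No arithmetic property of the $a_i$ enters.

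\section{Packings of polygon spaces}

Let $m\ge5$ and $n=m-3$. For generic $\alpha\in\R^m_{>0}$ let ${\rm Pol}(\alpha)$ be the space of polygons in $\R^3$ with side lengths $\alpha_1,\dots,\alpha_m$, modulo rigid motions. We assume that it is not empty. It is then a closed symplectic manifold of dimension $2n$. The lengths $d_1,\dots,d_n$ of the diagonals from the first vertex generate the bending flows, and we normalize the symplectic form so that these have period $2\pi$.

Put $d_0=\alpha_1$ and $d_{n+1}=\alpha_m$. Let $P(\alpha)\subset\R^n$ be the polytope defined by the triangle inequalities for the triples $(d_i,\alpha_{i+2},d_{i+1})$, $0\le i\le n$. By [KM], ${\rm Pol}(\alpha)$ has an open subset of full volume symplectomorphic to $M(2\pi\,{\rm Int}\,P(\alpha))$. Put
$$\rho(\alpha)=\min_j\ \min\Bigl\{\alpha_j,\ \sum_{i\ne j}\alpha_i-\alpha_j\Bigr\}>0 .$$

\hd{Proposition 5.1.}{\it The space ${\rm Pol}(\alpha)$ is fully packed by $N$ equal balls whenever
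$$N\ge\Bigl(\frac{m\Lambda_n}{2\pi\rho(\alpha)}\Bigr)^n\Vol({\rm Pol}(\alpha)).$$}

\hd{Proof.}Put $t=\rho(\alpha)/m$ and $\alpha'=\alpha-t(1,\dots,1)$. Each $\alpha'_j$ is positive and is at most the sum of the others, so $P(\alpha')$ is not empty. The triangle inequalities are linear in $(\alpha,d)$. Hence $P(\alpha)\supset P(\alpha')+tP(1,\dots,1)$. Since $P(1,\dots,1)$ contains the cube $(\frac12,\frac32)^n$, the polytope $P(\alpha)$ contains a translate of $\triangle^n(t)$. Now apply Theorem 1.3.\qed

The bound does not deteriorate as $\alpha$ approaches an interior wall, where the polygon space becomes singular.

\section{Related results}

\noindent{\bf 6.1. Symplectic blow-ups.}\quad Let $\Theta:\widetilde X\to X$ be the blow-up of $X$ at $N$ points, and let $e_1,\dots,e_N$ be the classes dual to the exceptional divisors. By [McPo], an embedding of $N$ disjoint closed balls of capacity $c$ gives a symplectic form on $\widetilde X$ in the class $\Theta^*[\omega]-c\sum e_i$. So Theorem 1.2 has the following consequence.

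\hd{Corollary 6.1.}{\it Let $L$ be an ample line bundle on a projective manifold $X$ of dimension $n$, and let $N\ge C_nL^n$. Then $\Theta^*c_1(L)-c\sum_ie_i$ is the class of a symplectic form for every $c>0$ with $Nc^n<L^n$.}

\hd{6.2. Seshadri constants.}By [OA1] and [OA2], the classes in Corollary 6.1 are K\"ahler when the points are very general and $N$ exceeds a threshold depending on $(X,L)$. Equivalently, the $N$-point Seshadri constant of $L$ is then $(L^n/N)^{1/n}$. Theorem 1.2 suggests that this threshold is also at most a dimensional constant times $L^n$. Our method does not prove this, since the curved cuts of Section 3.2 do not come from algebraic degenerations. It does show that no obstruction to such a bound can come from symplectic ball packings.

\end{document}
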